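\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}

\title{Torsion-free homology and $SU(2)$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

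\begin{document}

\begin{abstract}
We prove that if a compact, orientable, prime 3-manifold has infinite, torsion-free first homology and nonabelian fundamental group, then this group admits an irreducible $SU(2)$ representation. Among prime manifolds with torsion-free homology, the only case left is that of homology spheres, which is an open problem on Kirby's list. The proof rests on a sharp lower bound for the number of Chern--Simons values of a closed, irreducible 3-manifold with positive first Betti number, which requires no nondegeneracy hypothesis. As applications, we extend a theorem of Baldwin and Sivek on Stein fillings to all boundaries with torsion-free homology, and we show that every mapping class of a surface of genus at least $2$ fixes at least four $SU(2)$ characters.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{bs}, Baldwin and Sivek used instanton Floer homology to find $SU(2)$ representations for boundaries of Stein domains. Arguments of this kind must separate irreducible flat connections from reducible ones. They usually do so by assuming that the reducibles are nondegenerate in the Morse--Bott sense. In this paper, we separate the two kinds of connection by their Chern--Simons values instead, and obtain the following.

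\begin{theorem}\label{thm:main}
Let $M$ be a compact, connected, orientable, prime 3-manifold with no spherical boundary components. Suppose that $H_1(M;\Z)$ is torsion-free and nonzero. Then there is an irreducible representation $\pi_1(M)\to SU(2)$, unless $M$ is one of
\[ S^1\times S^2,\qquad T^3,\qquad S^1\times D^2,\qquad T^2\times[0,1]. \]
\end{theorem}

The four exceptions have abelian fundamental group, so they are necessary. So is some hypothesis on torsion, as we recall in Section~\ref{sec:examples}. The case excluded by the word ``nonzero'' is the following conjecture, which is Problem 3.105(A) of \cite{kirby}.

\begin{conjecture}\label{conj:kirby}
Every integer homology sphere other than $S^3$ has an irreducible $SU(2)$ representation.
\end{conjecture}

\begin{remark}
Our results fall short of Conjecture~\ref{conj:kirby}. The method needs a nonseparating surface, and it proves no new case of the conjecture. What it shows is that the analogous statement is true in every positive rank.
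\end{remark}

To our knowledge, the main cases of Theorem~\ref{thm:main} that were previously known through gauge theory are those in which $M$ is:
\begin{itemize}
\item the exterior of a knot in $S^3$, or the $0$-surgery on one \cite{km-dehn};
\item the exterior of a knot in a homology sphere (see \cite{km-excision,lpz});
\item the exterior of a link in $S^3$ \cite{xie-zhang}.
\end{itemize}
Sivek and Zentner \cite{sz} treat the closed geometric manifolds which are not hyperbolic. For a general closed, irreducible manifold with $b_1>0$, Kronheimer and Mrowka \cite{km-p,km-excision} produce $SO(3)$ representations. These have $w_2\neq0$, a choice made in order to exclude reducibles, so they do not lift to $SU(2)$.

Theorem~\ref{thm:main} has the following consequence for Stein fillings. When $Y$ is a homology sphere this is \cite[Theorem~1.1]{bs}, which we use in the proof.

\begin{corollary}\label{cor:stein}
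Let $W$ be a Stein domain whose boundary $Y$ has torsion-free first homology. Then there is an irreducible representation $\pi_1(Y)\to SU(2)$, unless $W$ is an integer homology ball or the boundary connected sum of one with $S^1\times B^3$ or $T^2\times D^2$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from an inequality which holds with no assumption on torsion. For a compact, connected manifold $N$, write
\[ R(N)=\Hom(\pi_1(N),SU(2)),\qquad \cX(N)=R(N)/SU(2). \]
If $Y$ is a closed, oriented 3-manifold, then the Chern--Simons invariant $\cs:R(Y)\to\R/\Z$ takes finitely many values. Let $s(Y)$ be their number. Given a connected surface $F\subset Y$, let $d(Y,F)$ be the dimension of the image of the restriction map $\cX(Y)\to\cX(F)$, which is a compact semialgebraic set. Our main technical result is the following.

\begin{theorem}\label{thm:cs}
Let $Y$ be a closed, oriented, irreducible 3-manifold, and let $F\subset Y$ be a connected, nonseparating, Thurston norm-minimizing surface of genus $g$. Then
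\[ s(Y)\cdot\left(\left\lfloor \frac{d(Y,F)}{2}\right\rfloor+1\right)\ \geq\ \begin{cases}2,& g=1,\\ 4,& g\geq2.\end{cases} \]
\end{theorem}

Both bounds are attained. To see how Theorem~\ref{thm:cs} is used, suppose that $H_1(Y)\cong\Z$ and that every representation is reducible. Then $R(Y)$ is connected, so $s(Y)=1$. Every representation is trivial on $F$, so $d(Y,F)=0$. This contradicts the theorem. Note that the reducibles may be arbitrarily degenerate here, since the Alexander polynomial of $Y$ may have multiple roots on the unit circle.

Theorem~\ref{thm:cs} also counts representations, again with no assumption of nondegeneracy.

\begin{corollary}\label{cor:three}
Let $Y$ be closed, oriented and irreducible, with $H_1(Y)\cong\Z$ and nonzero Thurston norm. Then $\pi_1(Y)$ has at least three conjugacy classes of irreducible $SU(2)$ representations. In particular, this holds for $0$-surgery on any knot in $S^3$ of genus at least $2$.
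\end{corollary}

\begin{corollary}\label{cor:mcg}
Every orientation-preserving diffeomorphism of a closed, oriented surface $\Sigma$ of genus at least $2$ fixes at least four points of $\cX(\Sigma)$.
\end{corollary}

The proof of Theorem~\ref{thm:cs} is a comparison of two rates. We embed $Y$ in a closed 4-manifold whose Donaldson invariants are nonzero on arbitrarily high powers of $F$. Each extra factor of $F$ raises the charge of the relevant instantons by $\frac14$, or by $\frac12$ if $F$ is a torus. We then spread these copies of $F$ along a long neck $[0,L]\times Y$, in groups of $\lfloor d(Y,F)/2\rfloor+1$. We choose the associated divisors so that no flat connection on $Y$ meets all of the divisors in a group. Each group therefore forces the instanton to move from one Chern--Simons value to a higher one, which costs at least $1/s(Y)$ on average.

\begin{remark}
Imposing cohomological conditions far apart along a trajectory is the idea behind the cup-length estimates for degenerate symplectic fixed points of Floer \cite{floer} and Schwarz \cite{schwarz}. Corollary~\ref{cor:mcg} is analogous to Fortune's theorem \cite{fortune} for $\mathbb{CP}^3$. In instanton theory, Chern--Simons values have been used to control degenerate flat connections in \cite{daemi,nst,dlme}, among others. The closed 4-manifold that we use is the one built by Kronheimer and Mrowka in \cite{km-p}. As in that paper and in \cite{bs}, our knowledge of its Donaldson invariants rests on the work of Feehan and Leness on Witten's conjecture.
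\end{remark}

\subsection{Organization}
Section~\ref{sec:background} collects the facts that we need about Chern--Simons invariants, Donaldson invariants, and taut foliations. In Section~\ref{sec:neck}, we prove Theorem~\ref{thm:cs}. In Section~\ref{sec:reps}, we combine it with some 3-manifold topology to prove Theorem~\ref{thm:main} and Corollary~\ref{cor:stein}. Section~\ref{sec:examples} contains the proofs of Corollaries~\ref{cor:three} and \ref{cor:mcg}, an extension to manifolds with small torsion, and examples showing that Theorem~\ref{thm:cs} is sharp.

\section{Background}\label{sec:background}

\subsection{Chern--Simons invariants}\label{ssec:cs}
Let $Y$ be a closed, oriented 3-manifold. An $SU(2)$ connection $B$ on $Y$ has a Chern--Simons invariant $\cs(B)\in\R/\Z$, which is gauge invariant and varies continuously with $B$. If $A$ is a connection on $[a,b]\times Y$, then
\begin{equation}\label{eq:energy}
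\frac{1}{8\pi^2}\int_{[a,b]\times Y}\tr(F_A\wedge F_A)\equiv \cs(A|_{\{b\}\times Y})-\cs(A|_{\{a\}\times Y})\pmod\Z.
\end{equation}
If $A$ is anti-self-dual for some metric, then the left side equals $\|F_A\|_{L^2}^2/8\pi^2$. We call this the \emph{energy} of $A$ on $[a,b]$.

Flat connections are critical points of $\cs$, so $\cs$ is constant on each component of the real algebraic set $R(Y)$. In particular $s(Y)$ is finite. A representation is reducible if and only if it is conjugate to $\chi\oplus\chi^{-1}$ for some $\chi:H_1(Y)\to U(1)$, or equivalently if and only if its image is abelian.

\begin{lemma}\label{lem:abelian}
Suppose that every element of $R(Y)$ is reducible, and let $F\subset Y$ be a connected, nonseparating, oriented surface. Then $d(Y,F)\leq b_1(Y)-1$. If $H_1(Y)$ is torsion-free, then $s(Y)=1$.
\end{lemma}

\begin{proof}
The restriction to $F$ of a character $\chi$ factors through the image of $H_1(F)\to H_1(Y)$. Classes in this image have zero intersection number with $F$, so the image has rank at most $b_1(Y)-1$. This proves the first claim. If $H_1(Y)$ is torsion-free, then $\Hom(H_1(Y),U(1))$ is connected, and hence so is $R(Y)$.
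\end{proof}

\subsection{Donaldson invariants}\label{ssec:donaldson}
Let $X$ be a closed, oriented, smooth 4-manifold with $H_1(X)=0$ and $b_2^+(X)>1$ odd. We write $D_X$ for its Donaldson invariant with $w=0$. It is a linear function on the symmetric algebra of $H_2(X)\oplus H_0(X)$, in which surfaces have degree $2$ and the point class $x$ has degree $4$.

If $X$ has simple type, then the structure theorem of Kronheimer and Mrowka \cite[Theorem~1.7]{km-embedded} says that
\begin{equation}\label{eq:structure}
\cD_X(h):=D_X\left(\left(1+\frac x2\right)e^h\right)=e^{h\cdot h/2}\sum_r\beta_re^{K_r\cdot h}.
\end{equation}
The sum is finite, the $\beta_r$ are nonzero rational numbers, and the $K_r\in H^2(X)$ are distinct. These are the \emph{basic classes} of $X$.

We recall how $D_X$ is computed; see \cite[\S9.2]{dk} and \cite[\S2]{km-embedded}. Let $\hat X=X\#\overline{\mathbb{CP}^2}$, with exceptional class $e$. Then $D_X(z)=\pm D^e_{\hat X}(ez)$. Given a monomial $z$, define $\kappa$ by
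\begin{equation}\label{eq:kappa}
8\kappa-3(1+b_2^+(X))=\deg(z)+2.
\end{equation}
Let $M_\kappa$ be the moduli space of projectively anti-self-dual connections on the $U(2)$ bundle over $\hat X$ with $c_1$ dual to $e$ and $c_2-\frac14c_1^2=\kappa$, for a generic metric. We take the determinant and its connection to be trivial away from the blow-up. There the points of $M_\kappa$ are anti-self-dual $SU(2)$ connections, and their energy is at most $\kappa$.

Represent the two-dimensional factors of $ez$ by embedded surfaces $\Sigma$ in general position, with small tubular neighborhoods $\nu(\Sigma)$. Each of them determines a line bundle $\mathcal L_\Sigma$ over the space $\cB^*(\nu(\Sigma))$ of irreducible connections modulo gauge. Let $V_\Sigma$ be the zero set of a smooth section of $\mathcal L_\Sigma$, chosen transverse to the moduli spaces and to their intersections with the other such sets. Up to normalization, $D_X(z)$ is a signed count of the points of $M_\kappa$ which restrict into every $V_\Sigma$ and satisfy a similar condition for each factor of $x$. The count does not depend on any of these choices. We only need the following consequence.

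\begin{proposition}\label{prop:exists}
If $D_X(z)\neq0$, then for every generic metric on $\hat X$ and every transverse choice of sections, some $[A]\in M_\kappa$ restricts into all of the sets $V_\Sigma$.
\end{proposition}

Suppose that $\Sigma$ is connected of genus $g$ and lies away from the blow-up. Then $\mathcal L_\Sigma$ has a convenient description \cite[\S5.2]{dk}. Fix a complex structure on $\Sigma$ and a line bundle $\xi\in\Pic^{g-1}(\Sigma)$. An $SU(2)$ connection $B$ on $\Sigma$ defines a rank $2$ holomorphic bundle $E_B$, and the $\bar\partial$-operator on $E_B\otimes\xi$ has index zero. The bundle $\mathcal L_\Sigma$ is pulled back from the determinant line of this family of operators. It therefore has a canonical section $\sigma_\xi$, with
\begin{equation}\label{eq:theta}
\sigma_\xi(B)=0\iff H^0(\Sigma;E_B\otimes\xi)\neq0.
\end{equation}
Usually one takes $\xi$ to be a spin structure, but the isomorphism class of the line bundle is the same for every $\xi$ because $\Pic^{g-1}(\Sigma)$ is connected. Condition \eqref{eq:theta} defines a closed subset of the space $\cB(\Sigma)$ of all connections modulo gauge, including the reducible ones.

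\subsection{Taut foliations and symplectic 4-manifolds}\label{ssec:foliations}
The following statement assembles several known results.

\begin{theorem}\label{thm:embed}
Let $Y$ and $F$ be as in Theorem~\ref{thm:cs}. Then $Y$ embeds in a closed, oriented, smooth 4-manifold $X$ such that:
\begin{itemize}
\item $H_1(X)=0$, $b_2^+(X)>1$ is odd, and $X$ has simple type;
\item $[F]$ is nonzero in $H_2(X;\R)$;
\item $X$ has a basic class $K$ with $|K\cdot F|=2g-2$.
\end{itemize}
\end{theorem}

\begin{proof}
By Gabai \cite[Theorem~5.5]{gabai}, $F$ is a leaf of a co-oriented taut foliation of $Y$, which is smooth if $g\geq2$. Such a foliation gives a symplectic form on $[-1,1]\times Y$ with weakly convex boundary, which is positive on the leaves in $\{0\}\times Y$. This is due to Eliashberg and Thurston \cite{et} for smooth foliations, and to Bowden \cite{bowden} and Kazez and Roberts \cite{kr} in general.

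Starting from this symplectic form, Kronheimer and Mrowka \cite[Proposition~15]{km-p} cap off both ends. They obtain a closed symplectic manifold $X$ with $H_1(X)=0$ and $b_2^+(X)>1$, which has the Euler characteristic and signature of a smooth hypersurface in $\mathbb{CP}^3$ of even degree at least $6$, and which contains a tight surface and a sphere of square $-1$. By \cite[Corollary~7]{km-p}, restated as \cite[Theorem~2.3]{bs}, such an $X$ has simple type, and its basic classes are its Seiberg--Witten basic classes. By Taubes \cite{taubes}, they include the canonical class $K$.

Finally, $F$ is a symplectic surface in $X$ with $F\cdot F=0$. Hence $[F]\neq0$, and $|K\cdot F|=2g-2$ by the adjunction formula.
\end{proof}

\section{Donaldson invariants and Chern--Simons values}\label{sec:neck}

This section is devoted to the proof of Theorem~\ref{thm:cs}. Throughout, we fix $Y$ and $F$ as in that theorem and $X$ as in Theorem~\ref{thm:embed}, and we abbreviate
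\[ s=s(Y),\qquad d=d(Y,F),\qquad n=\lfloor d/2\rfloor+1. \]
In Subsection~\ref{ssec:powers}, we find nonzero Donaldson invariants with $N$ factors of $F$ and bound their charge $\kappa$ from above. In Subsection~\ref{ssec:avoid}, we choose $n$ divisors which no flat connection on $Y$ meets simultaneously. In Subsection~\ref{ssec:stretch}, we use these divisors to bound $\kappa$ from below.

\subsection{Large powers of a surface}\label{ssec:powers}

\begin{lemma}\label{lem:powers}
There is a constant $C$ with the following property. For infinitely many $N$, there is a monomial $z_N$ such that $D_X(F^Nz_N)\neq0$, and such that the charge $\kappa_N$ associated to $F^Nz_N$ by \eqref{eq:kappa} satisfies
\[ \kappa_N\leq\begin{cases}N/2+C,& g=1,\\ N/4+C,& g\geq2.\end{cases} \]
\end{lemma}

\begin{proof}
Choose $H\in H_2(X)$ such that $F\cdot H\neq0$ and the integers $K_r\cdot H$ are distinct. This is possible because it only requires $H$ to avoid finitely many hyperplanes. For each integer $k$, let
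\[ f_k(t)=\sum_{K_r\cdot F=k}\beta_re^{(K_r\cdot H)t}. \]
By the choice of $H$, this function is not identically zero whenever the sum is nonempty. Since $F\cdot F=0$, differentiating \eqref{eq:structure} gives
\begin{equation}\label{eq:derivative}
\begin{aligned}
\sum_{j\geq0}D_X\left(\left(1+\frac x2\right)F^NH^j\right)\frac{t^j}{j!}
&=\left.\frac{\partial^N}{\partial u^N}\right|_{u=0}\cD_X(uF+tH)\\
&=e^{t^2H\cdot H/2}\sum_k\big(k+(F\cdot H)t\big)^Nf_k(t).
\end{aligned}
\end{equation}
If the right side vanishes to order exactly $j$ at $t=0$, then $D_X(F^Nz_N)\neq0$ for $z_N=H^j$ or for $z_N=H^jx$. In either case \eqref{eq:kappa} gives
\[ \kappa_N\leq (N+j)/4+C' \]
for a constant $C'$ depending only on $X$. It remains to bound $j$.

Suppose first that every basic class has $K_r\cdot F=0$, which by Theorem~\ref{thm:embed} forces $g=1$. Then $j=N+c$, where $c$ is the order of vanishing of $f_0$. This gives the stated bound.

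Otherwise, let $c$ be the smallest order of vanishing among the nonzero functions $f_k$ with $k\neq0$, and let $a_k$ be the coefficient of $t^c$ in $f_k$. For $N>c$, the term with $k=0$ in \eqref{eq:derivative} vanishes to order greater than $c$. The right side of \eqref{eq:derivative} is therefore
\[ \Big(\sum_{k\neq0}a_kk^N\Big)t^c+O(t^{c+1}). \]
The $a_k$ with $k\neq0$ are not all zero. By the nonvanishing of Vandermonde determinants, the coefficient of $t^c$ is nonzero for infinitely many $N$. For these $N$ we have $j=c$, so $\kappa_N\leq N/4+C$.
\end{proof}

\subsection{Avoiding flat connections}\label{ssec:avoid}
Fix a complex structure on $F$, and let $P=\Pic^{g-1}(F)$. Let $\mathcal K\subset\cX(F)$ be the image of $\cX(Y)$. We also regard $\mathcal K$ as a compact subset of $\cB(F)$.

\begin{lemma}\label{lem:avoid}
There are $\xi_1,\dots,\xi_n\in P$ and open sets $U_1,\dots,U_n\subset\cB(F)$ covering $\mathcal K$, such that $\sigma_{\xi_i}$ is nowhere zero on the closure of $U_i$ for each $i$.
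\end{lemma}

\begin{proof}
For $\rho\in R(F)$, the holomorphic bundle $E_\rho$ is semistable of rank $2$ and degree $0$. By a theorem of Raynaud \cite{raynaud}, the set
\[ \Theta_\rho=\{\xi\in P\mid H^0(F;E_\rho\otimes\xi)\neq0\} \]
is a proper subvariety of $P$. It therefore has real dimension at most $2g-2$. (When $\rho$ is reducible, which is the only case needed for Theorem~\ref{thm:main}, $\Theta_\rho$ is simply a union of two translates of the theta divisor.)

Consider the incidence set
\[ Z=\{([\rho],\xi_1,\dots,\xi_n)\in\mathcal K\times P^n\mid \xi_i\in\Theta_\rho\text{ for all }i\}. \]
The bundles $E_\rho\otimes\xi$ vary holomorphically over $\Hom(\pi_1(F),SL_2(\mathbb C))\times P$, so the condition $\xi\in\Theta_\rho$ is analytic. Hence $Z$ is a compact subanalytic set. Its fibers over $\mathcal K$ have dimension at most $n(2g-2)$. Since $d<2n$, we get
\[ \dim Z\leq d+n(2g-2)<2ng=\dim P^n. \]
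Thus some $(\xi_1,\dots,\xi_n)\in P^n$ is not in the image of $Z$.

By \eqref{eq:theta}, the open sets $\{\sigma_{\xi_i}\neq0\}$ then cover $\mathcal K$. Since $\cB(F)$ is metrizable and $\mathcal K$ is compact, we can shrink them to obtain the sets $U_i$.
\end{proof}

\subsection{Stretching the neck}\label{ssec:stretch}

\begin{proposition}\label{prop:neck}
Suppose that $D_X(F^Nz)\neq0$ for some monomial $z$, and let $\kappa$ be the charge associated to $F^Nz$. Then
\[ \lfloor N/n\rfloor\leq s(\kappa+1). \]
\end{proposition}

\begin{proof}
Let $m=\lfloor N/n\rfloor$. Form $\hat X$ by blowing up a point away from $Y$, and fix a metric on $Y$. For each large integer $T$, take a metric on $\hat X$ which contains the cylinder
\[ [0,(m+1)T]\times Y \]
as a neighborhood of $Y$. Perturb it to a generic metric which is within $1/T$ of the product metric on the cylinder, in the $C^T$ norm.

We represent $mn$ of the $N$ factors of $F$ by the disjoint surfaces
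\[ F_{j,i}=\Big\{jT+\frac{i}{n+1}\Big\}\times F,\qquad 1\leq j\leq m,\quad 1\leq i\leq n. \]
For $F_{j,i}$, we use the section $\sigma_{\xi_i}$ from Lemma~\ref{lem:avoid}, perturbed so as to be transverse. Since $\sigma_{\xi_i}$ has no zeros on the closure of $U_i$, the perturbation can be supported away from that closure. Thus no connection in $V_{F_{j,i}}$ restricts to an element of $U_i$ on $F_{j,i}$. We make arbitrary transverse choices for the remaining factors.

By Proposition~\ref{prop:exists}, for each $T$ there is an anti-self-dual $SU(2)$ connection $A_T$ on the cylinder, of energy at most $\kappa$, such that
\begin{equation}\label{eq:notin}
[A_T|_{F_{j,i}}]\notin U_i\quad\text{for all }i\text{ and }j.
\end{equation}

We first choose slices between the groups of surfaces on which $A_T$ is nearly flat. For $0\leq j\leq m$, the interval $[jT+1,(j+1)T]$ contains $\lfloor (T-1)/2\rfloor$ intervals of length $2$ with disjoint interiors. On one of them, say $[t_j-1,t_j+1]$, the energy of $A_T$ is at most $\kappa/\lfloor (T-1)/2\rfloor$. This tends to zero as $T\to\infty$. By Uhlenbeck's compactness theorem, we may pass to a subsequence along which each restriction $A_T|_{\{t_j\}\times Y}$ converges modulo gauge to a flat connection on $Y$.

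Let $c_0(T)\in[0,1]$ be a lift of $\cs(A_T|_{\{t_0\}\times Y})$, and let $c_j(T)$ be $c_0(T)$ plus the energy of $A_T$ on $[t_0,t_j]$. By \eqref{eq:energy}, $c_j(T)$ is a lift of $\cs(A_T|_{\{t_j\}\times Y})$. After passing to a further subsequence, these numbers converge to limits
\[ c_0\leq c_1\leq\dots\leq c_m\leq c_0+\kappa. \]
Each $c_j$ lies in the preimage $S\subset\R$ of the finite set $\cs(R(Y))\subset\R/\Z$.

We claim that $c_{j-1}<c_j$ for $1\leq j\leq m$. Suppose instead that $c_{j-1}=c_j$. The interval $[t_{j-1},t_j]$ contains $[jT-1,jT+2]$, so the energy of $A_T$ on the latter tends to zero. Translate by $-jT$ and apply Uhlenbeck's theorem again. A subsequence of the $A_T$ converges modulo gauge, smoothly on compact subsets of $(-1,2)\times Y$, to a flat connection. This limit is gauge equivalent to the pullback of a single flat connection on $Y$, with holonomy $\rho$ say. Consequently
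\[ [A_T|_{F_{j,i}}]\longrightarrow[\rho|_F]\in\mathcal K\quad\text{for every }i=1,\dots,n. \]
But $[\rho|_F]$ lies in one of the open sets $U_i$. For that $i$ and large $T$, this contradicts \eqref{eq:notin}, and the claim follows.

Thus $c_1,\dots,c_m$ are distinct elements of $S\cap(c_0,c_0+\kappa]$. Every half-open interval of length $1$ contains exactly $s$ elements of $S$, so $m\leq s(\kappa+1)$.
\end{proof}

\begin{remark}
The limiting flat connections in this proof may be reducible or degenerate. We never glue along them or compute an index. Transversality is used only on the closed manifold $\hat X$, for one value of $T$ at a time.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
Let $\gamma=2$ if $g=1$ and $\gamma=4$ if $g\geq2$. By Lemma~\ref{lem:powers} and Proposition~\ref{prop:neck}, we have
\[ \frac Nn-1\leq s\left(\frac N\gamma+C+1\right) \]
for infinitely many $N$. Dividing by $N$ and letting $N\to\infty$ gives $sn\geq\gamma$.
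\end{proof}

\section{Representations of fundamental groups}\label{sec:reps}

Following \cite{sz}, we say that a manifold is \emph{$SU(2)$-abelian} if its fundamental group has no irreducible $SU(2)$ representation. This property passes to any manifold whose fundamental group is a quotient, and in particular to Dehn fillings and connected summands.

In Subsection~\ref{ssec:quaternion}, we use the quaternion group to dispose of large Betti numbers. We then prove Theorem~\ref{thm:main} for closed manifolds in Subsection~\ref{ssec:closed}, and for manifolds with boundary in Subsection~\ref{ssec:boundary}. Throughout, $\F=\Z/2\Z$.

\subsection{Quaternionic representations}\label{ssec:quaternion}
If $H_1(M)$ is torsion-free, then every $a\in H^1(M;\F)$ is the reduction of an integral class. Therefore $a^2=\operatorname{Sq}^1a=0$.

\begin{lemma}\label{lem:q8}
Suppose that $H_1(M)$ is torsion-free, and that $a\cup a'=0$ for some linearly independent $a,a'\in H^1(M;\F)$. Then $M$ is not $SU(2)$-abelian.
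\end{lemma}

\begin{proof}
The pair $(a,a')$ is a surjection $\pi_1(M)\to\F^2$. The obstruction to lifting it to the quaternion group $Q_8\subset SU(2)$ is the class $a^2+aa'+a'^2$ in $H^2(\pi_1(M);\F)\subset H^2(M;\F)$, and this vanishes. Any lift has nonabelian image.
\end{proof}

To find such pairs we use some linear algebra. The first part of the following lemma is a special case of a theorem of Draisma and Shaw \cite{ds}, and the same argument gives the second.

\begin{lemma}\label{lem:singular}
Let $V$ be a vector space of dimension $b$ over $\F$, and let $\beta:V\times V\to V'$ be an alternating bilinear map. Then $\beta(a,a')=0$ for some linearly independent $a,a'\in V$ in each of the following cases:
\begin{enumerate}
\item $V'=V^*$, the trilinear form $\beta(a,a')(a'')$ is alternating, and $b=2$ or $b\geq4$;
\item $\dim V'\leq b-2$, or else $\dim V'=b-1$ and $b\geq3$.
\end{enumerate}
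\end{lemma}

\begin{proof}
Let $A(a)$ be the matrix of $\beta(a,\cdot)$. Its entries are linear forms in $a=(a_1,\dots,a_b)$, and $A(a)a=0$ identically. We want a nonzero $a$ for which $\dim\ker A(a)\geq2$. Any nonzero $a$ works in case (2) when $\dim V'\leq b-2$. The same is true in case (1) when $b$ is even, because alternating matrices have even rank.

In the remaining cases, let $v(a)$ be the vector of principal sub-Pfaffians of size $b-1$ in case (1), or of maximal minors in case (2). Then $A(a)v(a)=0$, and $v(a)=0$ exactly when $\dim\ker A(a)\geq2$. Over the field $\F(a_1,\dots,a_b)$, either $v=0$ or the kernel of $A(a)$ is spanned by $a$. In both cases $a_iv_j=a_jv_i$ for all $i$ and $j$, so $v(a)=p(a)\,a$ for a polynomial $p$.

This polynomial is homogeneous, of degree $(b-3)/2$ in case (1) and $b-2$ in case (2). The degree is positive and less than $b$. By Chevalley's theorem, $p$ vanishes at some nonzero $a\in V$.
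\end{proof}

\subsection{Closed manifolds}\label{ssec:closed}

\begin{lemma}\label{lem:t3}
Let $Y$ be closed, oriented and irreducible, with $b_1(Y)=3$. If the Thurston norm of $Y$ vanishes identically and the triple cup product on $H^1(Y;\Q)$ does not, then $Y\cong T^3$.
\end{lemma}

\begin{proof}
The group $H_2(Y;\Q)$ is spanned by incompressible tori, so there are three such tori $T_1,T_2,T_3$ with nonzero triple intersection number. Each can be isotoped into the characteristic Seifert submanifold of $Y$ \cite{js}. No two can be made disjoint, so they lie in the same component. There, each is isotopic to a vertical or a horizontal surface.

Three vertical tori are preimages of curves in the base. These curves have no triple points when in general position, so the triple intersection number would be zero. Hence some $T_i$ is horizontal. Since it is closed and nonseparating, $Y$ is a torus bundle with fiber $T_i$. The only torus bundle with $b_1=3$ is $T^3$.
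\end{proof}

\begin{proposition}\label{prop:closed}
Let $Y$ be closed, oriented, irreducible and $SU(2)$-abelian, and suppose that $H_1(Y)\cong\Z^b$ with $b\geq1$. Then $Y\cong T^3$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, the cup product on $H^1(Y;\F)$ is a map of the kind in Lemma~\ref{lem:singular}(1). Lemma~\ref{lem:q8} therefore shows that $b$ is $1$ or $3$. Lemma~\ref{lem:abelian} gives $s(Y)=1$.

Suppose that $b=1$. Let $F$ be a connected, norm-minimizing surface which generates $H_2(Y)$. Then $d(Y,F)=0$ by Lemma~\ref{lem:abelian}. The left side of the inequality in Theorem~\ref{thm:cs} equals $1$, which is a contradiction.

So $b=3$. Suppose that the Thurston norm of $Y$ is not identically zero. Some component $F$ of a norm-minimizing surface then has genus at least $2$, and this component is nonseparating and norm-minimizing. Lemma~\ref{lem:abelian} gives $d(Y,F)\leq2$. The left side in Theorem~\ref{thm:cs} is at most $2$ and the right side is $4$, which is again a contradiction.

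Thus the Thurston norm vanishes. If the rational triple cup product vanished too, then so would its reduction mod $2$, contrary to Lemma~\ref{lem:q8}. Lemma~\ref{lem:t3} now shows that $Y\cong T^3$.
\end{proof}

A closed, orientable, prime 3-manifold is either irreducible or $S^1\times S^2$, so this proves Theorem~\ref{thm:main} for closed manifolds.

\begin{proof}[Proof of Corollary~\ref{cor:stein}]
Suppose that $Y$ is $SU(2)$-abelian. At most one prime summand of $Y$ has $b_1>0$, since otherwise $\pi_1(Y)$ would surject onto a free group of rank $2$. By Proposition~\ref{prop:closed}, we can write $Y=Y_0\#Y_1$, where $Y_0$ is $S^3$, $S^1\times S^2$ or $T^3$, and $Y_1$ is an $SU(2)$-abelian homology sphere. Every $SU(2)$ representation of $\pi_1(Y_1)$ is then trivial.

The contact structure on $Y$ is tight, so it splits as a contact connected sum \cite{colin}. By a theorem of Eliashberg \cite[Theorem~16.7]{ce}, $W$ is the boundary connected sum of Stein fillings $W_0$ of $Y_0$ and $W_1$ of $Y_1$. The filling $W_1$ is an integer homology ball by \cite[Theorem~1.1]{bs}. The filling $W_0$ is diffeomorphic to $B^4$, $S^1\times B^3$ or $T^2\times D^2$, by results of Eliashberg \cite[Theorem~16.9]{ce} and Wendl \cite{wendl}.
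\end{proof}

\subsection{Manifolds with boundary}\label{ssec:boundary}
We begin with the case $H_1\cong\Z$, which follows from the closed case by doubling.

\begin{lemma}\label{lem:knot}
Let $M$ be compact, orientable and irreducible, with incompressible torus boundary and $H_1(M)\cong\Z$. Then $M$ is not $SU(2)$-abelian.
\end{lemma}

\begin{proof}
Since $\chi(M)=0$ and $H_1(M)$ is torsion-free, we have $H_1(M,\partial M)\cong H^2(M)=0$. Hence $H_1(\partial M)\to H_1(M)$ is onto. The double $DM$ is irreducible, and $H_1(DM)\cong\Z$ by the Mayer--Vietoris sequence.

Suppose that $M$ is $SU(2)$-abelian. Any $\rho\in R(DM)$ is abelian on each copy of $\pi_1(M)$, so it sends each copy onto $\rho(\pi_1(\partial M))$. The two copies generate $\pi_1(DM)$, so $\rho$ is abelian. This contradicts Proposition~\ref{prop:closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\partial M$ is nonempty, so that $M$ is irreducible. Suppose that $M$ is $SU(2)$-abelian and $H_1(M)\cong\Z^b$. We have $\chi(M)\leq0$ and
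\[ \dim H^2(M;\F)=b-1+\chi(M). \]
By Lemmas~\ref{lem:q8} and \ref{lem:singular}(2), we must have $\chi(M)=0$ and $b\leq2$. Thus $\partial M$ is a union of at most $b$ tori. If one of them is compressible then $M$ is a solid torus, so assume that they are all incompressible. Lemma~\ref{lem:knot} then gives $b=2$, and so $H^2(M;\F)\cong\F$.

Suppose that $\partial M$ is connected. Let $\tilde a$ generate $H^1(M,\partial M;\F)\cong\F$. Its image $a\in H^1(M;\F)$ is nonzero. The class $\tilde a$ is the reduction of a generator of $H^1(M,\partial M;\Z)\cong\Z$, so $a\cup\tilde a=\tilde a^2=0$. For any $a'\in H^1(M;\F)$, the product $a'\cup a$ therefore pairs trivially with $\tilde a$, and so it is zero by duality. This contradicts Lemma~\ref{lem:q8}.

Hence $\partial M=T_1\sqcup T_2$, and $[T_1]$ generates $H_2(M;\F)$. Over any field, the kernel of $H_1(\partial M)\to H_1(M)$ is isotropic, so it does not contain $H_1(T_1)$. It follows that there is a basis $\mu,\lambda$ of $H_1(T_1;\Z)$ and an identification $H_1(M)\cong\Z^2$ such that
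\[ p\mu+q\lambda\longmapsto(p,q\ell) \]
for some integer $\ell$. If $\ell$ is even, then some nonzero $a\in H^1(M;\F)$ vanishes on $T_1$. In that case $a\cup a'=0$ for every $a'$, again contrary to Lemma~\ref{lem:q8}. So $\ell$ is odd.

The Dehn filling $M(r)$ along $T_1$ has $H_1\cong\Z$ for every slope $r$ in either of the two families
\[ \{\mu+q\lambda\mid q\in\Z\}\qquad\text{and}\qquad\{p\mu+\lambda\mid p\text{ prime},\ p\nmid\ell\}. \]
Suppose that $M$ is not $T^2\times[0,1]$. By \cite[Theorem~2.4.3]{cgls} and \cite[Theorem~1]{wu}, the slopes $r$ for which $T_2$ compresses in $M(r)$ either number at most three, or all lie within distance $1$ of a single slope $r_0$. Whatever $r_0$ is, at least one of our two families has unbounded distance from it. So there is a slope $r$ such that $H_1(M(r))\cong\Z$ and $T_2$ is incompressible in $M(r)$.

The prime summand of $M(r)$ containing $T_2$ is $SU(2)$-abelian and satisfies the hypotheses of Lemma~\ref{lem:knot}. This is a contradiction, so $M\cong T^2\times[0,1]$.
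\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Counting representations}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
We may assume that there are only finitely many irreducible characters. Let $F$ be a connected, norm-minimizing surface which generates $H_2(Y)$; it has genus at least $2$. The reducible representations are trivial on $F$, so $d(Y,F)=0$, and Theorem~\ref{thm:cs} gives $s(Y)\geq4$. The reducibles form a connected set, so they account for only one of these values. The other three or more are attained by irreducibles.

For the last statement, $0$-surgery on a knot of genus $g\geq1$ is irreducible and has Thurston norm $2g-2$ \cite{gabai3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
Let $Y$ be the mapping torus of the diffeomorphism. It is irreducible, and its fiber $\Sigma$ is norm-minimizing. The image of $\cX(Y)\to\cX(\Sigma)$ is the fixed point set. If this set is finite, then $d(Y,\Sigma)=0$ and so $s(Y)\geq4$. It therefore suffices to show that $\cs(\rho)$ is determined by $\rho|_\Sigma$.

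The extensions to $\pi_1(Y)$ of a given representation of $\pi_1(\Sigma)$ form a torsor over its centralizer, which is $SU(2)$, $U(1)$ or $\{\pm1\}$. In the first two cases the set of extensions is connected, so $\cs$ is constant on it. In the third case there are two extensions, $\rho$ and $\rho\otimes\varepsilon$, where $\varepsilon$ is the sign character pulled back from the base circle.

These two extensions are joined by a path of flat $U(2)$ connections on the trivial bundle, obtained by twisting $\rho$ with $U(1)$ characters of the base. The Chern--Simons invariant associated to $\tr(F_A\wedge F_A)/8\pi^2$ is constant along this path, and $U(2)$ gauge transformations change it by integers. Hence $\cs(\rho)=\cs(\rho\otimes\varepsilon)$.
\end{proof}

\subsection{Manifolds with torsion}
Let $\chi$ be a character of $H_1(Y)$, and let $\tau$ be the first Chern class of the associated flat line bundle. It is a torsion class. The Chern--Simons invariant of $\chi\oplus\chi^{-1}$ is the self-linking $\lk(\tau,\tau)\in\Q/\Z$, up to a universal sign. Indeed, extend the line bundle over a 4-manifold bounded by $Y$. Then both quantities are, up to sign, the square of its first Chern class modulo $\Z$.

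For $b_1(Y)\leq2$, Lemma~\ref{lem:abelian} gives $d(Y,F)\leq1$ whenever $Y$ is $SU(2)$-abelian. Theorem~\ref{thm:cs} therefore implies the following.

\begin{corollary}
Let $Y$ be closed, oriented and irreducible, with $b_1(Y)\in\{1,2\}$ and nonzero Thurston norm. If $\tau\mapsto\lk(\tau,\tau)$ takes at most three values on the torsion subgroup of $H_1(Y)$, then there is an irreducible representation $\pi_1(Y)\to SU(2)$. This applies, for instance, when the torsion subgroup is cyclic of order at most $5$. \qed
\end{corollary}

Torsion cannot be ignored altogether, as was observed in \cite{sz}. The circle bundle over $T^2$ with Euler number $2$ has the nonabelian fundamental group
\[ \langle a,b,h\mid h\text{ central},\ [a,b]=h^2\rangle. \]
An irreducible $SU(2)$ representation would send $h$ to $\pm1$, and so it would send $a$ and $b$ to commuting elements. Hence this manifold is $SU(2)$-abelian. Its first homology is $\Z^2\oplus\Z/2\Z$. We do not know whether a closed, irreducible 3-manifold with nonzero Thurston norm can be $SU(2)$-abelian.

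\subsection{Sharpness}
For $Y=T^3$ and a coordinate torus $F$, the space $R(Y)$ is connected and $\cX(Y)$ maps onto the 2-dimensional space $\cX(F)$. Thus $s(Y)=1$ and $d(Y,F)=2$, and equality holds in Theorem~\ref{thm:cs} with $g=1$.

For $Y=S^1\times F$ with $F$ of genus $2$, a representation either is abelian or sends the circle factor to $\pm1$. Both $R(F)$ and the set of abelian representations are connected, so $R(Y)$ is connected. Moreover, $\cX(Y)$ maps onto the 6-dimensional space $\cX(F)$. Thus $s(Y)=1$ and $d(Y,F)=6$, and equality holds with $g=2$.

\end{document}
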